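\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathbb O}
\newcommand{\TT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
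\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\bS}{\mathbf S}
\newcommand{\one}{\mathbf 1}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\tD}{\widetilde D}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Av}{Av}

\title[Nilpotent covers as Coulomb branches]{Nilpotent covers as Coulomb branches:\\ S-duality for Slodowy slices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $e$ be a nilpotent element of a semisimple Lie algebra $\fg$. Losev, Mason-Brown and Matvieievskyi proposed that the nilpotent Slodowy slice at $e$ is symplectic dual to the affinization $X$ of a certain cover of the Barbasch--Vogan dual orbit. We obtain $X$ from gauge theory. Namely, we prove that $X$ is the Coulomb branch of the Gaiotto--Witten theory $T_\rho[G]$, defined by pairing the regular sheaf on the affine Grassmannian with a generalized Whittaker sheaf. Equivalently, $X$ is the S-dual of the equivariant Slodowy slice. The result holds for every $e$ in every type.

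The quantized Coulomb branch is the canonical quantization of $X$, the kernel of its comoment map is the special unipotent ideal, and the mass parameters give the universal deformation. As an application, we extend the Casselman--Shalika formula for the Whittaker integral of a spherical Hecke function to all nilpotent orbits.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Symplectic duality and gauge theories}
Symplectic duality \cite{BLPW} pairs conical symplectic singularities so that deformations of one correspond to torus actions on the other. The model example consists of the Higgs and Coulomb branches of a three-dimensional $\cN=4$ gauge theory. There the duality is a construction: Braverman, Finkelberg and Nakajima \cite{BFN1} build the second variety out of the data that define the first. For other expected pairs one has only a rule matching the two sides, supported by comparisons of invariants. This paper gives a construction for the main family of such pairs in Lie theory.

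\subsection{Slodowy slices and nilpotent covers}
Let $G$ be a simply connected semisimple group and $G^\vee$ its adjoint Langlands dual. To lighten the notation, we exchange the roles that $G$ and $G^\vee$ play in \cite{HKM,LMBM}. Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple in $\fg$ and $\OO$ the orbit of $e$. Put $\chi=(e,-)$ for a nondegenerate invariant form, and let $S(\chi)\subset\fg^*$ be the Slodowy slice. Let $T_e$ be a maximal torus of the centralizer of the triple and $L=Z_G(T_e)$, so that $e$ is distinguished in $\fl$.

The \emph{special unipotent ideal} $I(\OO)\subset U(\fg^\vee)$ is the maximal ideal with infinitesimal character $h/2$. Its associated variety is the closure of an orbit $D(\OO)$, the Barbasch--Vogan dual of $\OO$ \cite{BV}. Let $\widetilde\OO_L$ be the universal $L^\vee$-equivariant cover of the orbit dual to $L\cdot e$, and let $\tD(\OO)$ be the cover of $D(\OO)$ birationally induced from it. Losev, Mason-Brown and Matvieievskyi \cite[Section 9.3]{LMBM} proposed that
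\[
S(\chi)\cap\cN\qquad\text{and}\qquad X=\Spec\CC[\tD(\OO)]
\]
are symplectic dual. Hoang, Krylov and Matvieievskyi \cite{HKM} tested the proposal against the Hikita conjecture and proved a refined form of that conjecture when $e$ is regular in $\fl$. They observed that for most of these pairs no gauge theory is known to have the two varieties as its branches, and raised the problem of finding one \cite[Section 1.1]{HKM}.

\subsection{The theory $T_\rho[G]$}\label{ss:def}
Physics suggests a candidate. Gaiotto and Witten \cite{GW} introduced a theory $T[G]$ whose branches are the nilpotent cones of $G$ and $G^\vee$. Imposing the Nahm pole $\rho=(e,h,f)$ gives a theory $T_\rho[G]$ with Higgs branch $S(\chi)\cap\cN$. In general it has no known description by a group and a representation. Its Coulomb branch can nevertheless be defined with the ring objects of \cite{BFN3}, as follows.

Put $K=\Bbbk((t))$, $O=\Bbbk[[t]]$ and $\Gr=G_K/G_O$, with base point $x_0$. We use $l$-adic sheaves over $\Bbbk=\overline{\mathbb F}_p$ for large $p$, and identify $\overline{\mathbb Q}_l$ with $\CC$. Let $\IC_V$ be the perverse sheaf attached to a representation $V$ of $G^\vee$. The ring object of $T[G]$ is the regular sheaf $\cR=\bigoplus_V V^*\otimes\IC_V$, where $V$ runs over the irreducible representations.

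Let $\fg=\bigoplus\fg(i)$ be the grading by $h$. Choose a $T_e$-stable subspace $\ell\subset\fg(-1)$, isotropic for $\chi([-,-])$, and let $U$ be the unipotent group with Lie algebra $\mathfrak u=\ell\oplus\bigoplus_{i\le-2}\fg(i)$. For Lagrangian $\ell$, the reductions of $\cN$ and $T^*G$ by $(U,\chi)$ are $S(\chi)\cap\cN$ and $G\times S(\chi)$. The character
\[
\psi\colon U_K\to\mathbb G_a,\qquad \psi(u)=\Res\,(e,\log u)\,dt,
\]
descends to a function on the orbit $i\colon\Gr_U=U_Kx_0\hookrightarrow\Gr$. Let $\cL$ be the pullback of an Artin--Schreier sheaf under $\psi$. Let $\TT=\Gm$ act by $s\cdot g(t)=s^{-h}g(s^2t)s^h$. The torus $A=T_e\times\TT$ preserves $\psi$. For a subtorus $H\subset A$ set
\begin{equation}\label{eq:F}
F_H(\cG)=H^*_H(\Gr_U,\cL\otimes i^!\cG),
\end{equation}
and omit $H$ when it is trivial. We have $H^*_A(\mathrm{pt})=\CC[\ft_e,\hbar]$. In Section \ref{sec:algebra} we show that convolution makes
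\[
M=F(\cR),\qquad \cA=F_\TT(\cR)/(\hbar-1),\qquad \cA_{\ft_e,\hbar}=F_A(\cR)
\]
into algebras with Hamiltonian $G^\vee$-actions. The \emph{Coulomb branch} of $T_\rho[G]$ is $\Spec M$.

Formula \eqref{eq:F} is Nakajima's formula for the S-dual of a cotangent bundle \cite{Nak}, written for $G/U$ and twisted by $\psi$. In the language of \cite[Section 8]{BZSV}, $M$ is the Plancherel algebra of the twisted cotangent bundle $G\times S(\chi)$. Gaiotto and Witten, and in more precise form Chacaltana, Distler and Tachikawa \cite{CDT}, predicted that this Coulomb branch is described by the dual orbit together with a finite group. Combined with the proposal of \cite{LMBM}, the prediction reads as follows.

\begin{conj}\label{conj}
The Coulomb branch of $T_\rho[G]$ is $X=\Spec\CC[\tD(\OO)]$.
\end{conj}

Let us list what was known. For $e=0$ the conjecture is a theorem of \cite{ABG}. For regular $e$ it follows from the geometric Casselman--Shalika formula \cite{FGV}. In type $A$ the theory has a quiver description, and the Coulomb branch of the quiver is computed in \cite{BFN2}; see also \cite{Nak}. In other classical types there are Hilbert series computations for orthosymplectic quivers \cite{CHMZ}, and the work of Finkelberg, Hanany and Nakajima reported in \cite{HKM}. Ginzburg \cite{Gin} studies the S-duals of $T^*(G/H)$ for reductive $H$. We know of no earlier result that covers general $e$. One difficulty is that for $e\ne0$ the image of $X$ contains no regular element, so the usual method of restricting to the Kostant slice gives no information.

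\subsection{Main results}
Let $\fh_X$ be the Namikawa space of $X$, and let $\cA_{\fh_X,\hbar}(X)$ be the universal graded quantization over it.

\begin{theorem}\label{main}
Conjecture \ref{conj} holds for every $G$ and every $e$. More precisely:
\begin{enumerate}
\item There is an isomorphism of graded Poisson algebras $M\simeq\CC[\tD(\OO)]$, compatible with the $G^\vee$-actions and the moment maps.
\item The algebra $\cA$ is the canonical quantization of $X$, and the kernel of $U(\fg^\vee)\to\cA$ is $I(\OO)$.
\item There is an isomorphism of graded algebras $\cA_{\ft_e,\hbar}\simeq\cA_{\fh_X,\hbar}(X)$ lying over a linear isomorphism $\ft_e\simeq\fh_X$.
\end{enumerate}
\end{theorem}

The definition of $M$ mentions neither the dual orbit nor its cover. The theorem thus recovers both from the slice, together with the exchange $\ft_e\simeq\fh_X$ required by symplectic duality. The infinitesimal character $h/2$ appears because $\psi$ is invariant under loop rotation only after the twist by $h$.

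Our argument has three parts and uses no case analysis. First we reduce \eqref{eq:F} to a Whittaker functor on a finite-dimensional flag variety with a single relevant orbit. This gives purity, and hence flatness of the deformations. Next, localization at $\hbar=1$ shows that $\cA$ is simple and identifies the kernel. Finally, at $\hbar=0$, we show that $M$ is Cohen--Macaulay and self-dual, and we bound the degree of the self-duality by Artin vanishing. The bound forces the degeneration of $\cA$ to $M$ to be generically reduced, so $M$ is the ring of functions on a cover.

Several ideas are borrowed. The reduction in Lemma \ref{baby} adapts an argument of Rodier and M\oe glin--Waldspurger \cite{MW}, used for sheaves by Raskin \cite{Ras}. Lemma \ref{hopf} is modeled on the uniqueness of integrals in a Hopf algebra \cite{LS}. The action of a Hecke category on Whittaker sheaves is in the spirit of Losev--Ostrik \cite{LO}. Davis and Mason-Brown \cite{DMB} proved a Cohen--Macaulay property for the Hodge filtration on unipotent representations; our filtration and our proof are different.

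\subsection{Applications}
Imposing a second Nahm pole gives the parabolic Slodowy varieties of \cite{HKM} (Section \ref{ss:parabolic}). Taking traces of Frobenius gives a formula for the generalized Whittaker integral of any spherical Hecke function in terms of the graded character of $\CC[X]$ (Corollary \ref{trace}).

\subsection{Structure of the paper}
Section \ref{sec:prelim} states the results we quote. Section \ref{sec:whit} contains the geometry of the functor $F$, and Section \ref{sec:algebra} constructs the product. Sections \ref{sec:one} and \ref{sec:zero} treat $\hbar=1$ and $\hbar=0$. Theorem \ref{main} is proved in Section \ref{sec:proof}, and the corollaries in Section \ref{sec:cor}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
We take $p$ large in terms of the root system, so that $\mathfrak{sl}_2$-theory, Bala--Carter theory and exponentials of nilpotent elements work as in characteristic zero. The group $G^\vee$ is complex. All data are defined over some $\mathbb F_q$, so Frobenius acts on cohomology. A graded space is \emph{pure} if its degree $j$ part has weight $j$. For sheaves, $\Ext$ means the sum over all degrees.

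Fix a maximal torus $T$ containing $T_e$ and the image of the cocharacter $h$. Put $\ft=X_*(T)\otimes\CC$ and $\ft_e=X_*(T_e)\otimes\CC$. Infinitesimal characters of $\cU=U(\fg^\vee)$ are points of $\ft/W$. Let $\cU_\hbar$ be the Rees algebra and $\bS=\mathrm{Sym}(\fg^\vee)$, with $\fg^\vee$ and $\hbar$ in degree $2$.

We use two standard facts. First, a complex that is equivariant under a connected group against a nontrivial rank one character sheaf has zero cohomology and zero compactly supported cohomology. Call a point \emph{irrelevant} for a group with character $\psi$ if its stabilizer contains a subgroup that $\psi$ maps isomorphically onto $\mathbb G_a$. Sheaves equivariant against $\cL^{\pm1}$ have zero stalks and costalks at such points. Second, we use the localization theorem for torus-equivariant constructible complexes.

\subsection{Quantizations of $X$}
Let $W_X$ be the Namikawa Weyl group and $\cA_{\fh_X}(X)=\cA_{\fh_X,\hbar}(X)/(\hbar-1)$. Its fiber at $0\in\fh_X$ is the \emph{canonical quantization}.

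\begin{prop}[{\cite[Sections 7.2, 8.1, 9.2]{LMBM}, \cite[Section 3]{Lo2}}]\label{lmbm}\leavevmode
\begin{enumerate}
\item[(a)] The kernel of the map from $\cU$ to the canonical quantization of $X$ is $I(\OO)$.
\item[(b)] We have $\fh_X=\ft_e$. The general fiber of the flat deformation of $X$ over $\fh_X$ is $G^\vee\times^{L^\vee}\Spec\CC[\widetilde\OO_L]$. In particular, $\CC[X]\simeq\mathrm{Ind}_{L^\vee}^{G^\vee}\CC[\widetilde\OO_L]$ as $G^\vee$-modules.
\item[(c)] The quantization with parameter $\eta\in\fh_X$ has infinitesimal character $h/2+\eta$.
\item[(d)] Every filtered quantization of a graded Poisson deformation of $X$ over a positively graded base $B$ is pulled back from $\cA_{\fh_X}(X)^{W_X}$ along a filtered homomorphism $\CC[\fh_X]^{W_X}\to B$. The isomorphism induces the identity on $\CC[X]$.
\end{enumerate}
\end{prop}

\subsection{Restriction to a Slodowy slice}
Fix $\chi^\vee\in D(\OO)$. Let $S(\chi^\vee)$ be its Slodowy slice, $C\subset G^\vee$ the centralizer of its $\mathfrak{sl}_2$-triple, and $\cW$ its finite $W$-algebra.

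\begin{prop}[{\cite[Section 3.4 and Theorem 4.1.1]{Lo1}}]\label{dagger}
There is an exact monoidal functor $\cB\mapsto\cB_\dagger$ from Harish-Chandra $\cU$-bimodules to $C$-equivariant $\cW$-bimodules with the following properties.
\begin{enumerate}
\item[(a)] A good filtration on $\cB$ induces one on $\cB_\dagger$, with $\gr\cB_\dagger=\gr\cB\otimes_\bS\CC[S(\chi^\vee)]$ in the Kazhdan grading. This is compatible with algebra structures.
\item[(b)] Every $C$-stable subbimodule of finite codimension in $\cB_\dagger$ has the form $\cB'_\dagger$ for a subbimodule $\cB'\subset\cB$.
\end{enumerate}
\end{prop}

\subsection{The derived Satake equivalence}
Write $\one$ for the skyscraper sheaf at $x_0$, and normalize $\IC_V$ to have weight zero.

\begin{prop}[{\cite[Theorems 2, 4, 5]{BF}; see \cite[Section 6.7]{BZSV} for Frobenius}]\label{satake}\leavevmode
\begin{enumerate}
\item[(a)] The objects $\IC_V\in D^b_{G_O\rtimes\Gm}(\Gr)$, with $\Ext$ as morphisms, form a monoidal category equivalent to that of the free Harish-Chandra bimodules $\cU_\hbar\otimes V$. The equivalence identifies $\Ext(\one,\one)=\CC[\ft,\hbar]^W$ with the center of $\cU_\hbar$ by the Harish-Chandra isomorphism.
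\item[(b)] Without loop rotation the same holds with the equivariant modules $\bS\otimes V$. The $\IC_V$ generate $D^b_{G_O}(\Gr)$, and Frobenius acts on $\Ext^j(\IC_V,\IC_{V'})$ by $q^{j/2}$.
\end{enumerate}
\end{prop}

Convolution is proper. Hence, for equivariant sheaves on partial affine flag varieties, convolution with a complex has left and right adjoints. Both are given by convolution with the dual complex, up to shift and Tate twist. We denote monoidal duals by $\cG^\vee$.

\section{Generalized Whittaker sheaves}\label{sec:whit}

\subsection{A parahoric subgroup}
For rational $m>0$, give $t^n\fg(i)$ the depth $2n-mi$. Let $\cP_{m,r}$ and $\cP_{m,r+}$ be the Moy--Prasad subgroups of depth $\ge r$ and $>r$. For $m=1$ the depth is the weight of $\TT$. Put $\cP=\cP_{1,0}$ and $\cP^+=\cP_{1,0+}$. The Levi factor of $\cP$ is
\[
G'=G_K^\TT=t^{h/2}Z_G((-1)^h)t^{-h/2},\qquad \mathrm{Lie}\,G'=\bigoplus_n t^n\fg(2n).
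\]
It is connected, because $G$ is simply connected. The group $P'=G'\cap G_O$ is a parabolic subgroup of $G'$ with Levi factor $G_0=Z_G(h)$. The group $U'=G'\cap U_K$ is the unipotent radical of the opposite parabolic.

The components of $\Gr^\TT$ are the orbits $G't^\mu x_0$. Let $Z=G'x_0=G'/P'$, and let $Z^+=\cP x_0$ be its attracting set, with maps $\pi\colon Z^+\to Z$ and $\iota\colon Z^+\to\Gr$. Put $\cI=U'\cP^+$, and extend $\psi|_{U'}$ to $\cI$ trivially on $\cP^+$. Every affine root subgroup of $\cP$ lies in $G_O$ or in $U_K$. Therefore
\[
Y:=\cI x_0=(U_K\cap\cP)x_0=\pi^{-1}(U'x_0).
\]
This variety is closed in $\Gr_U$ and is open and dense in $Z^+$. On $Y$ the sheaf $\cL$ is pulled back from the big cell $U'x_0\subset Z$. Note that $Z\subset\overline Y\subset\overline{\Gr}_U$.

\subsection{Cleanness}

\begin{lemma}\label{clean}
\begin{enumerate}
\item[(a)] Every point of $\overline{\Gr}_U\setminus\Gr_U$ is irrelevant for $U_K$.
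\item[(b)] Every point of $\overline Y\setminus Y$ is irrelevant for $\cI$, and every point of $Z\setminus U'x_0$ is irrelevant for $U'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define a character $\theta$ of $G_0$ and a polynomial $\varphi$ on $\fg(2)$ by
\[
\theta(g)=\prod_{i>0}\det(g|\fg(i))^{2i},\qquad
\varphi(x)=\prod_{i>0}\det\big((\ad x)^i\colon\fg(-i)\to\fg(i)\big)^i .
\]
Then $\varphi(gx)=\theta(g)\varphi(x)$ and $\varphi(e)\neq0$. Let $N$ be the group with Lie algebra $\bigoplus_{i<0}\fg(i)$. Write $y\in\Gr$ as $ngx_0$ with $n\in N_K$ and $g\in G_0(K)$, and let $\deg y$ be the valuation of $\theta(g)$. Thus $\deg(t^\mu x_0)$ is the Killing product of $h$ and $\mu$. Since $\varphi$ takes integral values on $\fg(2)\otimes O$, we get
\begin{equation}\label{eq:deg}
\deg y>0\quad\Longrightarrow\quad \Ad(g)^{-1}e\notin\fg(2)\otimes O .
\end{equation}

(a) Choose positive roots so that $h$ is dominant. By the closure relations for semi-infinite orbits \cite[Section 3]{MV}, a point $y\in\overline{\Gr}_U$ lies in the negative semi-infinite orbit of $t^\nu x_0$ for some sum $\nu$ of positive coroots. Hence $\deg y\ge0$. If $\deg y=0$, then $\nu$ is a sum of coroots of $G_0$, so $y$ lies in the neutral component of $\Gr_{G_0N}$. This component is locally closed in $\Gr$, and $\Gr_U$ is closed in it because $G_0N/U$ is affine. So boundary points have positive degree.

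For such a point, \eqref{eq:deg} gives $\xi\in\Ad(g)(\fg(-2)\otimes O)$ with $\Res(e,\xi)dt\ne0$. The subgroup $n\exp(\Bbbk\xi)n^{-1}\subset U_K$ fixes $y$. Conjugation by $n$ does not change the values of $\psi$ on it, so $y$ is irrelevant.

(b) By the Bruhat decomposition of $G'$, every $\cI$-orbit in $\Gr$, and every $U'$-orbit in $Z$, contains a point $y=gt^\mu x_0$ with $g\in G_0$. If $y\in\overline Y\setminus Y$, then $y$ is a boundary point of $\Gr_U$, and so $\deg y>0$. By \eqref{eq:deg} there is a root vector $e_\alpha\in\fg(-2)$ with $\langle\alpha,\mu\rangle\le-1$ and $(e,\Ad(g)e_\alpha)\ne0$. The subgroup $\exp(\Bbbk\,t^{-1}\Ad(g)e_\alpha)\subset U'$ fixes $y$, as required.
\end{proof}

\subsection{Reduction to a flag variety}

\begin{lemma}\label{baby}
For every $G_O\rtimes\Gm$-equivariant complex $\cG$, the natural map $H^*_H(Y,\cL\otimes i_Y^!\cG)\to F_H(\cG)$ is an isomorphism. For trivial $H$, $G_O$-equivariance suffices.
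\end{lemma}

\begin{proof}
We may forget $H$. By Verdier duality it is enough to show that
\[
H^*_c(\Gr_U\setminus Y,\cL^{-1}\otimes\cG)=0
\]
for every $G_O$-equivariant $\cG$. Put $U_m=U_K\cap\cP_{m,0}$, $U_m^+=U_K\cap\cP_{m,0+}$ and $Y_m=U_mx_0$. The varieties $Y_m$, $m\ge1$, increase from $Y_1=Y$ and exhaust $\Gr_U$. They jump at a discrete set of values of $m$, and $U_m^+=U_{m'}$ for $m'$ slightly smaller than $m$. So it suffices to prove the vanishing on each fiber of $Y_m\to U_m/U_m^+$ over a point $\bar u\ne1$, for $m>1$.

Put $r=2m-2$, the depth of $t^{-1}\fg(-2)$. The formula $\Res(e,-)dt$ defines a character $\psi_r$ of $\cP_{m,r}/\cP_{m,r+}$. If $t^n\fg(i)$ has depth $\ge r$ and $n<0$, then $i\le-2$. Hence
\[
\cP_{m,r}=(U_K\cap\cP_{m,r})\,J,\qquad J=G_O\cap\cP_{m,r}.
\]
The character $\psi_r$ equals $\psi$ on the first factor and is trivial on the second. The group $U_m$ normalizes $\cP_{m,r}$. Writing $gux_0=u(u^{-1}gu)x_0$, we see that $J$ preserves the fiber over $\bar u$ and that
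\[
\psi(gux_0)=\psi(ux_0)+\psi_r(u^{-1}gu),\qquad g\in J.
\]
Since $\cG$ is $J$-equivariant, it remains to see that the last term is a nonzero linear form in the depth $r$ component $\bar g$ of $g$.

This form is $\Res(\Ad(\bar u)e,\bar g)dt$. Write $\bar u=\exp\sum_i t^{mi/2}\xi_i$ with $\xi_i\in\mathfrak u\cap\fg(i)$. Take the largest $i$ with $\xi_i\ne0$, and put $n=mi/2\le-1$. The component of $\Ad(\bar u)e$ in $\fg(i+2)\otimes K$ is $t^n[\xi_i,e]$, which is nonzero because $i<0$. It pairs nontrivially with $t^{-n-1}\fg(-i-2)$. This space has depth $r$ and lies in $\fg_O$, which proves the lemma.
\end{proof}

For $\cF\in D^b_{P'}(Z)$ put $\phi(\cF)=H^*(U'x_0,\cL\otimes\cF)$. The lemma gives
\begin{equation}\label{eq:hl}
F(\cG)=\phi(\pi_*\iota^!\cG),
\end{equation}
and similarly with equivariance. By Lemma \ref{clean}(b), the $!$- and $*$-extensions of $\cL^{-1}$ from $U'x_0$ to $Z$ agree. Call this extension $\delta_0$. By the same lemma, every complex on $Z$ that is $U'$-equivariant against $\cL^{-1}$ is a sum of shifts of $\delta_0$.

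\subsection{Purity}

\begin{prop}\label{pure}
\begin{enumerate}
\item[(a)] We have $\delta_0*\cF=\delta_0\otimes\phi(\cF)$. If $\cF$ is perverse, then $\phi(\cF)$ lies in degree $0$.
\item[(b)] The space $F(\IC_V)$ is finite-dimensional and pure. The module $F_H(\IC_V)$ is free over $H^*_H(\mathrm{pt})$ and specializes to $F(\IC_V)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $a\colon U'\times Z\to Z$ be the action map. As convolution is proper and $\delta_0$ is clean,
\[
a_!(\cL^{-1}\boxtimes\cF)=\delta_0*\cF=a_*(\cL^{-1}\boxtimes\cF).
\]
Over the big cell, $a$ is a trivial fibration. Taking stalks at $x_0$ gives
\[
H^*_c(U'x_0,\cL\otimes\cF)=(\delta_0*\cF)_{x_0}=\phi(\cF).
\]
The cell is affine, so (a) follows from Artin vanishing. Deligne's weight estimates for $H_c^*$ and $H^*$ show that $\phi$ preserves purity. The complex $\pi_*\iota^!\IC_V$ is pure by Braden's theorem \cite{Bra}. So $F(\IC_V)$ is pure by \eqref{eq:hl}, and the Leray spectral sequence for $F_H$ degenerates by weights.
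\end{proof}

\section{The Coulomb branch algebra}\label{sec:algebra}

\subsection{The product}
The product is that of \cite{BFN3}, except that $\Gr_U$ is not closed in $\Gr$. Lemma \ref{clean} makes up for this.

Let $\cG_1,\cG_2$ be objects of the form $\IC_V$. Let $\mathrm{pr},\mathrm{mult}\colon G_K\times^{G_O}\Gr\to\Gr$ be the projection and the multiplication. Take the $!$-restriction of $\cG_1\widetilde\boxtimes\cG_2$ to $\mathrm{mult}^{-1}(\Gr_U)$, tensor it with $\cL$, and push it forward by $\mathrm{pr}_*$. Call the resulting complex $\mathcal H$. By base change,
\[
F_H(\cG_1*\cG_2)=H^*_H(\Gr,\mathcal H).
\]
The costalk of $\mathcal H$ at $y=gx_0$ is $i_y^!\cG_1\otimes F(g_*\cG_2)$. The sheaf $g_*\cG_2$ is equivariant under the stabilizer of $y$ in $U_K$, so the costalk vanishes if $y$ is irrelevant. Thus the $!$-restriction of $\mathcal H$ to the boundary of $\Gr_U$ is zero.

Over $\Gr_U$ our space is $U_K\times^{U_O}\Gr_U$. The character $\psi$ is additive, and $U_O$ is pro-unipotent, so the K\"unneth formula applies. With tensor products taken over $H^*_H(\mathrm{pt})$, the product is
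\begin{equation}\label{eq:prod}
F_H(\cG_1)\otimes F_H(\cG_2)=H^*_H(\Gr_U,i^!\mathcal H)\xleftarrow{\ \sim\ }H^*_{H,\overline{\Gr}_U}(\Gr,\mathcal H)\longrightarrow H^*_H(\Gr,\mathcal H).
\end{equation}
Here the middle term is cohomology with supports. For three factors, both bracketings equal the map defined in the same way with both intermediate points in $\overline{\Gr}_U$. Hence $F_H$ is lax monoidal, and $F_H(\one)=H^*_H(\mathrm{pt})$.

By Proposition \ref{satake}, $F_A(\cR)$ is then an algebra with a $G^\vee$-action and a quantum comoment map from $\cU_\hbar$. The center of $\cU_\hbar$ acts through the restriction $H^*_{G\times\Gm}(\mathrm{pt})\to H^*_A(\mathrm{pt})$. At $\hbar=1$ and $\zeta\in\ft_e$, the infinitesimal character is therefore $\zeta-h/2$, which is $W_L$-conjugate to $\zeta+h/2$. By Proposition \ref{pure}, $\cA$ is filtered with $\gr\cA=M$.

We will use the following translation. Regard $F_\TT/(\hbar-1)$ as a functor $F_1$ on free Harish-Chandra $\cU$-bimodules. Then
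\begin{equation}\label{eq:transl}
F_1(\cB)=(\cA\otimes_\cU\cB)^{G^\vee}=\Hom(\cA,\cA\otimes_\cU\cB),
\end{equation}
where $\Hom$ is taken in equivariant $(\cA,\cU)$-bimodules, and the product is composition. In particular, $\cA^{G^\vee}=\CC$.

\subsection{Commutativity}

\begin{prop}\label{comm}
The algebras $F_{T_e}(\cR)$ and $M$ are graded commutative.
\end{prop}

\begin{proof}
We use fusion, as in \cite{BFN3}. Consider the Beilinson--Drinfeld Grassmannian over $\mathbb A^1$ with modifications at $t=0$ and $t=a$. It contains the corresponding Grassmannian of $U$, on which $\psi$ is defined as the sum of the residues. Apply the construction \eqref{eq:F} to the fusion product of $\cG_1$ and $\cG_2$, relative to $\mathbb A^1$. We get a $T_e$-equivariant complex $\mathcal M$ on $\mathbb A^1$ whose costalk at $0$ computes $F_{T_e}(\cG_1*\cG_2)$.

Now carry out \eqref{eq:prod} on the global convolution space. The boundary again contributes nothing: for $a\ne0$ it is not in the image of $\mathrm{pr}$, and for $a=0$ it is irrelevant. We obtain a morphism $\mathcal C\to\mathcal M$, where $\mathcal C$ is the constant complex computing $F_{T_e}(\cG_1)\otimes F_{T_e}(\cG_2)$. Over $\mathbb A^1\setminus0$ this morphism is the K\"unneth isomorphism, and on costalks at $0$ it is the product.

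The opposite order of convolution gives a second morphism with the same restriction to $\mathbb A^1\setminus0$. The difference of the two factors through $\mathcal C\to0_*0^*\mathcal C$. It vanishes on costalks, because $0^!\mathcal C\to0^*\mathcal C$ is multiplication by the Euler class of a trivial line. The commutativity constraint of the Satake category is defined by fusion \cite{MV}, and no sign correction arises since $G$ is simply connected. The claim follows.
\end{proof}

\section{The specialization $\hbar=1$}\label{sec:one}

\subsection{Simplicity}
Let $\gamma$ be the infinitesimal character $h/2$. For a bimodule $\cB$, let $\cB_{[\gamma]}$ be the generalized $\gamma$-eigenspace of the right action of the center.

\begin{prop}\label{absorb}
For every free Harish-Chandra bimodule $\cB$, evaluation gives an isomorphism $F_1(\cB)\otimes\cA\to(\cA\otimes_\cU\cB)_{[\gamma]}$.
\end{prop}

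\begin{proof}
It suffices to check this after applying $(-\otimes_\cU\cB_2)^{G^\vee}$ for all free $\cB_2$. By \eqref{eq:transl}, we must show that the product
\[
F_1(\cB)\otimes F_1(\cB_2)\to F_1(\cB\otimes_\cU\cB_2)
\]
is an isomorphism onto the generalized $\gamma$-eigenspace of the center acting between the two factors.

Geometrically, this action is multiplication on $H^*_\TT(\Gr,\mathcal H)$ by the characteristic classes of the tautological $G$-bundle on $\Gr$. The center acts by $\gamma$ on the source of \eqref{eq:prod}, and the cone of \eqref{eq:prod} is $H^*_\TT(\Gr\setminus\overline{\Gr}_U,\mathcal H)$. By localization, the eigenvalues on the cone at $\hbar=1$ come from fixed components other than $Z$.

The torus $\TT$ acts on the fiber of the bundle at $t^\mu x_0$ by the cocharacter $2\mu-h$. So the component $G't^\mu x_0$ contributes the infinitesimal character $\mu-h/2$. Suppose that this equals $\gamma$, that is, $\mu=h/2-wh/2$ for some $w\in W$. Then $w$ fixes $(-1)^h$, so $t^\mu\dot w=t^{h/2}\dot wt^{-h/2}$ lies in $G'$, and the component is $Z$. Hence $\gamma$ does not occur in the cone.
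\end{proof}

\begin{cor}\label{simple}
\begin{enumerate}
\item[(a)] The only $G^\vee$-stable left ideals of $\cA$ are $0$ and $\cA$.
\item[(b)] Let $\cB$ be a Harish-Chandra bimodule with right infinitesimal character $\gamma$. Then $\cA\otimes_\cU\cB\simeq\cA^{\oplus n}$ as equivariant $(\cA,\cU)$-bimodules, for some $n$.
\end{enumerate}
\end{cor}

\begin{proof}
A nonzero stable left ideal $J$ is an $(\cA,\cU)$-subbimodule. It receives a nonzero map from $\cA\otimes_\cU\cB$ for some free $\cB$, and this map factors through the $\gamma$-component. By Proposition \ref{absorb}, $J$ receives a nonzero map from $\cA$. So $J$ contains a nonzero invariant element, and $J=\cA$. In (b), the bimodule is a quotient of a finite sum of copies of $\cA$, which is simple by (a).
\end{proof}

\subsection{The special unipotent ideal}

\begin{prop}\label{kernel}
The kernel of $\cU\to\cA$ is $I(\OO)$.
\end{prop}

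\begin{proof}
Let $\cU_\gamma$ be the central quotient and $\tau\colon\cU_\gamma\to\CC$ the projection to invariants. Every proper two-sided ideal lies in $\ker\tau$. So the maximal ideal $I\subset\cU_\gamma$ is the radical of the form $\tau(ab)$. It is enough to show that $I$ maps to zero in $\cA$.

Use a subscript $1$ for the specialization $\hbar=1$, and let $i_0$ be the inclusion of $x_0$. By Proposition \ref{satake}, $(\cU_\gamma\otimes V)^{G^\vee}=H^*_\TT(i_0^!\IC_V)_1$. The form corresponds to the composition pairing between $\Ext(\one,\IC_V)$ and $\Ext(\IC_V,\one)$. Thus $(I\otimes V)^{G^\vee}$ is the kernel of the map
\[
H^*_\TT(i_0^!\IC_V)_1\to H^*_\TT(i_0^*\IC_V)_1.
\]
Put $\cF=\pi_*\iota^!\IC_V$. This map factors as
\[
H^*_\TT(i_0^!\IC_V)_1\to H^*_\TT(i_0^!\cF)_1\to H^*_\TT(i_0^*\cF)_1\to H^*_\TT(i_0^*\IC_V)_1,
\]
and the outer arrows are isomorphisms by localization. By \eqref{eq:hl}, the map to $(\cA\otimes V)^{G^\vee}$ is the first arrow followed by the map induced by $i_0^!\cF\to\phi(\cF)$.

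The complex $\cF$ is pure, so it is $\TT$-equivariantly a sum of shifted simple perverse sheaves $\cF'$. As $\TT$ acts trivially on $Z$, for each $\cF'$ the equivariant maps are obtained from the nonequivariant ones by extension of scalars. An element of $(I\otimes V)^{G^\vee}$ has zero components in the summands supported at $x_0$, because $i_0^!=i_0^*$ for them. For any other summand, $i_0^!\cF'$ lies in positive degrees, while $\phi(\cF')$ lies in degree $0$ by Proposition \ref{pure}. So the element maps to zero.
\end{proof}

\section{The specialization $\hbar=0$}\label{sec:zero}

The goal of this section is the following statement. We work without torus equivariance.

\begin{prop}\label{CM}
The $\bS$-module $M$ is finitely generated and Cohen--Macaulay. Let $c$ be its codimension. There are an integer $d\le\dim G$ and an isomorphism of $G^\vee$-equivariant $\bS$-modules $\Ext^c_\bS(M,\bS)\simeq M$ that raises degrees by $c+d$.
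\end{prop}

\subsection{The representing object}
Let $\mathrm{Wh}$ be the category of complexes on $\Gr$ that are $\cI$-equivariant against $\cL^{-1}$. Let $\delta\in\mathrm{Wh}$ be the extension of $\cL^{-1}$ from $Y$, which is clean by Lemma \ref{clean}. Consider
\[
\Phi\colon D^b_{G_O}(\Gr)\to\mathrm{Wh},\qquad\Phi(\cG)=\delta*\cG.
\]
By cleanness, $\Phi$ is the $*$-averaging over $\cI$, and also the $!$-averaging shifted by $[-2\dim Y]$. So $\Phi$ has a left adjoint $\Phi^L$ and a right adjoint $\Phi^R$. Up to Tate twist, $\Phi^R=\Av_*^{G_O}[2\dim Y]$. Put $\cK=\Phi^R\delta$. Lemma \ref{baby} gives
\begin{equation}\label{eq:rep}
\Ext(\Phi^L\delta,\cG)=\Ext(\delta,\delta*\cG)=F(\cG),\qquad
\Ext(\cG^\vee,\cK)=\Ext(\delta*\cG^\vee,\delta)=F(\cG).
\end{equation}
The second equality says that $M$ is the cohomology of the object $\cK$ under the derived Satake equivalence. Since $\cK$ is bounded and constructible, $M$ is finitely generated.

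\begin{lemma}\label{artin}
The complex $\cK$ lies in perverse degrees $\le\dim G$.
\end{lemma}

\begin{proof}
Let $G_1\subset G_O$ be the first congruence subgroup. The sheaf $\delta$ is equivariant under $G_1\cap\cP^+$. The quotient $G_1/(G_1\cap\cP^+)$ is an affine space with tangent space $\bigoplus_{n\ge1,\,i\ge2n}t^n\fg(i)$. The tangent space of $Y$ is $\bigoplus_{n\le-1,\,i\le2n}t^n\fg(i)$, which has the same dimension.

By Artin vanishing, $*$-averaging over a smooth affine variety raises perverse degrees by at most its dimension. Now $\delta[2\dim Y]$ lies in perverse degree $-\dim Y$. Averaging over $G_1$ gives degrees $\le0$, and averaging further over $G$ gives degrees $\le\dim G$.
\end{proof}

\subsection{Self-duality}

\begin{lemma}\label{hopf}
There are a one-dimensional graded Frobenius module $\Lambda$ and natural Frobenius-equivariant isomorphisms $\Ext(\cK,\cG)\simeq\Lambda\otimes F(\cG)$. The degree $-d$ of $\Lambda$ satisfies $d\le\dim G$.
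\end{lemma}

\begin{proof}
We first work on $Z$. Consider the functor $\av=\delta_0*-$ from $D^b_{P'}(Z)$ to the category of sums of shifts of $\delta_0$. By cleanness, its adjoints $\av^L$ and $\av^R$ are the $!$- and $*$-averaging over $P'$, up to shift and twist. Put $\cE_!=\av^L\delta_0$ and $\cE_*=\av^R\delta_0$.

Averaging on the left commutes with convolution on the right. So Proposition \ref{pure}(a) gives $\cE_**\cF=\cE_*\otimes\phi(\cF)$. Also
\[
\phi(\cF^\vee)^*=\Ext(\delta_0*\cF^\vee,\delta_0)=\phi(\cF)=\Ext(\cE_!,\cF).
\]
Put $\Lambda_0=\Ext(\cE_*,\one)$. We obtain, naturally in $\cF$,
\begin{equation}\label{eq:hopf}
\Ext(\cE_*,\cF)=\Ext(\cE_**\cF^\vee,\one)=\Lambda_0\otimes\phi(\cF)=\Lambda_0\otimes\Ext(\cE_!,\cF).
\end{equation}
Take $\cF=\cE_*$. By adjunction the left side is $\phi(\cE_*)^*$. It is finite-dimensional, and it is nonzero because $\Ext(\one,\cE_*)=\CC$. Comparing dimensions gives $\dim\Lambda_0=1$. By the Yoneda lemma, $\cE_*\simeq\Lambda_0^*\otimes\cE_!$.

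Now let $\cQ=P'\cP^+$, a parahoric subgroup with $\cP/\cQ=Z$. Let $\Delta$ be the $!$-extension of the constant sheaf on $\cQ x_0$. Then $\delta=\delta_0*\Delta$, with convolution over $\cQ$. So $\Phi$ is the composite of
\[
\Delta*-\colon D^b_{G_O}(\Gr)\to D^b_\cQ(\Gr)
\qquad\text{and}\qquad
\delta_0*-\colon D^b_\cQ(\Gr)\to\mathrm{Wh}.
\]
The adjoints of the second functor are again averagings over $P'$, and they take $\delta$ to $\cE_!*\Delta$ and $\cE_**\Delta$. Both adjoints of the first functor are $\Delta^\vee*-$, up to shift and twist. Hence, up to shifts and twists,
\[
\Phi^L\delta=\Delta^\vee*\cE_!*\Delta,\qquad \cK=\Delta^\vee*\cE_**\Delta.
\]
So $\cK\simeq\Lambda^*\otimes\Phi^L\delta$ for a graded line $\Lambda$, and \eqref{eq:rep} gives the first claim. Each step is canonical and therefore commutes with Frobenius. Finally, $\Lambda=\Ext(\cK,\one)$, so the bound on $d$ follows from Lemma \ref{artin}.
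\end{proof}

\begin{proof}[Proof of Proposition \ref{CM}]
Choose a finite equivariant free resolution of $M$. By Proposition \ref{satake}(b), it lifts to a presentation of $\cK$ as an iterated cone of sums of shifted sheaves $\IC_{V'}$. This gives the usual spectral sequence
\[
E_2^{i,j}=\big(\Ext^i_\bS(M,\bS)\otimes V\big)^{G^\vee}_j\ \Longrightarrow\ \Ext^{i+j}(\cK,\IC_V),
\]
where $j$ is the internal degree. From $E_2$ on it does not depend on the resolution, so Frobenius acts on it.

Both $\bS$ and $M$ are pure, so $E_2^{i,j}$ has weight $j$. The differentials change $j$ and therefore vanish. Thus $E_2^{i,j}$ is the weight $j$ part of $\Ext^{i+j}(\cK,\IC_V)$.

By Lemma \ref{hopf} and the purity of $F(\IC_V)$, degree minus weight is a constant $c$ on $\Ext(\cK,\IC_V)$, and $c$ does not depend on $V$. Hence $\Ext^i_\bS(M,\bS)=0$ for $i\neq c$, which means that $M$ is Cohen--Macaulay of codimension $c$. Moreover,
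\[
\big(\Ext^c_\bS(M,\bS)\otimes V\big)^{G^\vee}_j=F^{c+j+d}(\IC_V)=(M\otimes V)^{G^\vee}_{c+j+d}.
\]
These identifications are natural for all morphisms between the modules $\bS\otimes V$. So they come from an isomorphism of equivariant $\bS$-modules.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The Coulomb branch is a nilpotent cover}
By Propositions \ref{CM} and \ref{kernel}, $\cA$ is a Harish-Chandra bimodule that contains $\cU/I(\OO)$ and is annihilated by $I(\OO)$. So the support of $M=\gr\cA$ is $\overline{D(\OO)}$, and $c=\dim S(\chi^\vee)$. The algebra
\[
R=M\otimes_\bS\CC[S(\chi^\vee)]=\gr\cA_\dagger
\]
is finite-dimensional and nonzero. We give it the Kazhdan grading.

\begin{lemma}\label{reduced}
The algebra $R$ is a product of copies of $\CC$, placed in degree $0$.
\end{lemma}

\begin{proof}
We first show that $\cA_\dagger$ is semisimple. By Proposition \ref{dagger}(b), its radical is $\cB_\dagger$ for a subbimodule $\cB\subset\cA$. The stable left ideal $\cA\cB$ satisfies $(\cA\cB)_\dagger=\cB_\dagger\ne\cA_\dagger$. So it is zero by Corollary \ref{simple}(a), and the radical vanishes.

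Next we bound the degrees of $R$. The map $G^\vee\times S(\chi^\vee)\to(\fg^\vee)^*$ is smooth. Hence restriction to the slice is exact on equivariant modules and commutes with $\Ext$. The coordinates on the slice have degrees $n_i+2$, where $n_1,\dots,n_c$ are the highest weights of $\fg^\vee$ as an $\mathfrak{sl}_2$-module. These degrees add up to $\dim G+c$. So the degree $j$ part of $\Ext^c(R,\CC[S(\chi^\vee)])$ is dual to $R_{-j-\dim G-c}$, and Proposition \ref{CM} gives
\[
\dim R_a=\dim R_{d-\dim G-a}\qquad\text{for all }a.
\]
As $d\le\dim G$, the degrees $a_1,\dots,a_n$ of a homogeneous basis of $R$ satisfy $\sum a_i\le0$.

Lift this basis to a basis $r_1,\dots,r_n$ of $\cA_\dagger$, and consider the trace form $\tr(r_ir_j)$ of the regular representation. An entry is zero if $a_i+a_j<0$, and it equals the corresponding entry for $R$ if $a_i+a_j=0$. A nonzero term $\prod_i\tr(r_ir_{\sigma(i)})$ of the determinant has $a_i+a_{\sigma(i)}\ge0$ for all $i$. These numbers add up to $2\sum a_i\le0$, so all of them are zero. Therefore $\cA_\dagger$ and $R$ have the same discriminant, and $R$ is semisimple.

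By Proposition \ref{comm}, $R$ is supercommutative for the parity inherited from the cohomological degree. Its odd part generates a nilpotent ideal and so vanishes. Thus $R$ is commutative and reduced. Homogeneous elements of nonzero degree are nilpotent, so $R=R_0$.
\end{proof}

The module $M$ is Cohen--Macaulay, and the boundary of $D(\OO)$ has codimension at least $2$ in its support. So $M$ is the space of sections of its restriction to the complement of the boundary. By Lemma \ref{reduced}, this restriction is the structure sheaf of a reduced equivariant finite cover $\widetilde\OO\to D(\OO)$ with fiber $\Sigma=\Spec R$. Hence $M$ is even and commutative, and
\[
M=\CC[\widetilde\OO].
\]
The cover is connected, since $M^{G^\vee}=\CC$. The grading and the Poisson bracket of $M$ lift those of $D(\OO)$, and such lifts to an \'etale cover are unique.

\subsection{Identification of the cover}

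\begin{lemma}\label{dominate}
There is an equivariant covering map $\widetilde\OO\to\tD(\OO)$ over $D(\OO)$.
\end{lemma}

\begin{proof}
Let $\cA'$ be the canonical quantization of $X$, and let $\Sigma'$ be the fiber of $\tD(\OO)$ over $\chi^\vee$. The graded algebras $\gr\cA_\dagger$ and $\gr\cA'_\dagger$ lie in degree $0$. So $\cA_\dagger=\CC[\Sigma]$ and $\cA'_\dagger=\CC[\Sigma']$, with $C$ acting by permutations.

By Propositions \ref{kernel} and \ref{lmbm}(a), the algebra $\cW/I(\OO)_\dagger$ embeds in both. It therefore equals $\CC[\Sigma_0]$ for a common quotient $\Sigma_0$ of $\Sigma$ and $\Sigma'$. Apply $\dagger$ to the isomorphism $\cA\otimes_\cU\cA'\simeq\cA^{\oplus n}$ of Corollary \ref{simple}(b). We get
\[
\CC[\Sigma\times_{\Sigma_0}\Sigma']\simeq\CC[\Sigma]^{\oplus n}
\]
as $C$-equivariant $\CC[\Sigma]$-modules. Taking fibers at $y\in\Sigma$, we see that the stabilizer $C_y$ acts trivially on the nonempty set of points of $\Sigma'$ with the same image as $y$. So $C_y$ fixes a point of $\Sigma'$, which gives the map.
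\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
If $e$ is distinguished, then $\tD(\OO)$ is the universal equivariant cover, and Lemma \ref{dominate} finishes the proof.

In general, let $M_L$ be the Coulomb branch algebra of $e$ for the derived group $L_{\mathrm{der}}$, which is simply connected. The center of $L^\vee$ is connected, so the distinguished case gives $M_L=\CC[\widetilde\OO_L]$.

We compute the rank of the free module $F_{T_e}(\IC_V)$ by localization. The fixed locus of $T_e$ in $\Gr_U$ is $\Gr_{U\cap L}\subset\Gr_{L_{\mathrm{der}}}$. After localization, the $!$-restriction of $\IC_V$ to $\Gr_{L_{\mathrm{der}}}$ agrees with its hyperbolic restriction. The latter is the perverse sheaf attached to $V^{Z(L^\vee)}$, by the compatibility of the Satake equivalence with Levi subgroups. Therefore
\[
\dim(M\otimes V)^{G^\vee}=\dim(M_L\otimes V)^{L^\vee}=\dim(\CC[X]\otimes V)^{G^\vee},
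\]
where the second equality is Proposition \ref{lmbm}(b). These multiplicities are finite. So the embedding $\CC[X]\subset M$ of Lemma \ref{dominate} is an equality.
\end{proof}

\subsection{Quantization and deformation}

\begin{proof}[Proof of Theorem \ref{main}(2) and (3)]
By Propositions \ref{pure} and \ref{comm}, $\cA_{\ft_e,\hbar}/(\hbar-1)$ is a filtered quantization of a graded Poisson deformation of $X$ over $\ft_e$. By Proposition \ref{lmbm}(d), it is pulled back along a morphism $\kappa\colon\ft_e\to\fh_X/W_X$. The isomorphism respects the quantum comoment maps, because a lift of the classical comoment map of a semisimple Lie algebra is unique.

Compare infinitesimal characters using Proposition \ref{lmbm}(c). For each $\zeta\in\ft_e$ there is $w\in W$ such that $w(h/2+\zeta)-h/2$ lies in $\fh_X=\ft_e$ and maps to $\kappa(\zeta)$. For fixed $w$ this is a closed condition on $\zeta$. As $\ft_e$ is irreducible, one element $w$ works for all $\zeta$. Then $w\ft_e=\ft_e$ and $wh-h\in\ft_e$. Both $h$ and $wh$ are orthogonal to $\ft_e$, so $wh=h$.

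Thus $\kappa$ lifts to the linear isomorphism $w\colon\ft_e\to\fh_X$. Passing to Rees algebras gives (3). Setting $\zeta=0$ and using Proposition \ref{kernel} gives (2).
\end{proof}

\section{Corollaries}\label{sec:cor}

\subsection{Parabolic Slodowy varieties}\label{ss:parabolic}
A second nilpotent element $\chi'\in(\fg^\vee)^*$ gives the theory $T_\rho^\sigma[G]$ of \cite{GW}. Its Coulomb branch is obtained from that of $T_\rho[G]$ by Hamiltonian reduction at $\chi'$ with respect to the corresponding unipotent subgroup of $G^\vee$. By Theorem \ref{main}, the result is
\[
X\times_{(\fg^\vee)^*}S(\chi').
\]
Suppose that $e$ is regular in the Levi factor of a parabolic subgroup $P$. Then $X=\Spec\CC[T^*(G^\vee/P^\vee)]$, and this fiber product is the affinization of the preimage of $S(\chi')$ in $T^*(G^\vee/P^\vee)$. When $\chi'$ is also regular in a Levi subalgebra, these are the parabolic Slodowy varieties of \cite{HKM}. Exchanging $(G,\chi)$ with $(G^\vee,\chi')$ produces the variety proposed there as the dual.

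\subsection{Generalized Whittaker integrals}
Let $G$ be split over $\mathbb F_q$, let the triple be defined over $\mathbb F_q$, and take $\ell=0$. Put $\mathbf F=\mathbb F_q((t))$. Let $\Psi$ be the composite of $\psi$ with a nontrivial character of $\mathbb F_q$. Let $f_V$ be the spherical Hecke function on $G(\mathbf F)$ whose Satake transform is the character of $V$. Give $U(\mathbb F_q[[t]])$ volume one.

\begin{cor}\label{trace}
There is a deck transformation $\sigma$ of $\tD(\OO)\to D(\OO)$ such that, for every $V$,
\[
\int_{U(\mathbf F)}f_V(u)\Psi(u)\,du=\sum_{j\ge0}q^{-j}\,\tr\Big(\sigma,\big(\CC[X]_{2j}\otimes V\big)^{G^\vee}\Big).
\]
\end{cor}

\begin{proof}
Choose $\cL$ so that $\cL^{-1}$ has trace function $\Psi$. The operator equal to $q^{-j}\mathrm{Fr}$ on $M_{2j}$ is an algebra automorphism of $M=\CC[X]$. It commutes with $G^\vee$ and fixes the image of $\bS$, by Proposition \ref{satake}(b). So it is a deck transformation, which we call $\sigma^{-1}$. By the Grothendieck trace formula, the integral is the trace of Frobenius on $H^*_c(\Gr_U,\cL^{-1}\otimes\IC_V)$. This space is dual to $F(\IC_V)=(M\otimes V)^{G^\vee}$.
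\end{proof}

For $e=0$ this is the classical expression for $f_V(1)$ through the generalized exponents of $V$. For regular $e$ the variety $X$ is a point, and the integral vanishes for nontrivial irreducible $V$, as in the Casselman--Shalika formula.

\begin{example}
Let $G=G_2$ and let $e$ be subregular, so that $e\in\fg(2)$ is a separable binary cubic form. Here $X$ is the closure of the minimal orbit of $\mathfrak{so}_8$, and the deck group is $S_3$.

Let $V$ be the $7$-dimensional representation. Then $f_V$ is $q^{-3}$ times the characteristic function of its Schubert variety. This variety meets $\Gr_U$ in the product of a line with the cone over the twisted cubic. If $e$ has $n$ roots in $\mathbb P^1(\mathbb F_q)$, the integral is
\[
q^{-3}\cdot q\,\big(1+qn-(q+1)\big)=q^{-1}(n-1).
\]
On the other side, $\CC[X]_2=\mathfrak{so}_8=\fg_2\oplus(V\otimes\CC^2)$, where $\CC^2$ is the reflection representation of $S_3$. The trace on $\CC^2$ of the permutation of the roots by Frobenius is $n-1$, in agreement with the corollary.
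\end{example}

\end{document}
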